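# Translating Loops into Shared Objects: Consensus Numbers of Finite Types Are Undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** In wait-free computing, the power of a shared object type is measured by its consensus number, i.e., the largest number of processes that can agree on a value using objects of that type and registers. Whether this number is at least $n$ is undecidable for types with infinitely many states. It is decidable for finite deterministic types that are readable, read-modify-write, or one-shot. For finite types in general, the question has remained open.

We show that it is undecidable, already for two processes and deterministic types. We translate a loop in a finite simplicial complex and a number $N\ge 2$ into a finite deterministic type. Its consensus number is at least $N$ if the loop is contractible, and it is $1$ otherwise. The type makes the processes commit to the vertices of a walk and penalizes incompatible commitments. Consequently, having consensus number at least $n$ is $\Sigma^0_1$-complete for every $n\ge2$, and no algorithm approximates consensus numbers within a constant factor.

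## 1 Introduction

Consensus is the task of letting asynchronous processes agree on one of their inputs. A solution is *wait-free* if every process decides after finitely many of its own steps, however the others are delayed. The *consensus number* $\mathrm{cons}(T)$ of a type $T$ is the largest number of processes for which objects of type $T$ and registers admit such a solution. Herlihy [8] showed that $T$ and registers implement every object for $n$ processes exactly if $\mathrm{cons}(T)\ge n$. Deciding this inequality is a distributed synthesis problem: given the transition table of $T$, we ask whether a protocol exists.

**Deciding Consensus Numbers.** Jayanti and Toueg [12] proved undecidability for types with infinitely many states, which can simulate a Turing machine internally. For finite deterministic types, Ruppert [18] gave a decision procedure if the type is readable or read-modify-write. Herlihy and Ruppert [10] gave one if each process accesses each object at most once. The characterization for readable types has since been carried over to recoverable consensus [4, 15]. The survey of Fich and Ruppert [5] leaves the case of arbitrary finite types open.

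A related problem asks whether a given *task* is solvable from registers. For three processes, Gafni and Koutsoupias [7] and Herlihy and Rajsbaum [9] proved this undecidable using the contractibility of loops. For two processes, it is decidable [3]. These results vary the task and fix the type, whereas we fix the task and vary the type.

**Translation.** We reduce contractibility to the existence of a consensus protocol. Two processes suffice because the time over which they access one object supplies the second dimension of a homotopy.

Our construction resembles the use of *commitments* by Beutner, Finkbeiner, and Hecking-Harbusch [2] in asynchronous games (a similar explicit choice appears in [14]). There, a player first records its choice in its state, and an uncontrollable action leads to a losing state if the recorded choices clash. A restriction on strategies thereby becomes a condition that a finite system can check. In shared memory, a pending operation is such a commitment: the process cannot withdraw it, and the scheduler decides when it takes effect. Our type penalizes consecutive commitments to non-adjacent vertices of a graph. Two simultaneous commitments must therefore span a triangle with the current vertex, so their order does not affect the homotopy class of the resulting walk.

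Three difficulties remain. A finite object has to recognize commitments that arrive arbitrarily late. A deterministic object has to conceal its penalty, since a visible penalty could itself be used to solve consensus. Finally, a protocol may use any number of objects, and several copies of a type can be stronger than one [11].

We borrow some ideas. Objects that withhold a consensus value until the processes pass a test occur in the nondeterministic constructions of Schenk [19] and of Lo and Hadzilacos [13]. Reading a reordering of steps as a homotopy goes back to Pratt [16]. Our impossibility proof iterates the valency argument of [6, 8].

## 2 Examples

Our object stores a hidden bit, set by the first process to arrive, and a pebble on a graph. The bit can be read only after the pebble has traveled from $s$ to $t$. A process moves the pebble by committing to a vertex. If that vertex is neither the pebble's position nor adjacent to it, the bit is erased. There are two routes from $s$ to $t$, and each of two teams can unlock one of them. The rest of the graph is available once both routes are unlocked.

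First, consider the cycle $s,u,t,v$ together with a hub $c$ adjacent to all four vertices. The routes are $(s,u,t)$ and $(s,v,t)$. Using only registers, two processes can select equal or consecutive walks from the list
$$(s,u,t),\qquad(s,c,t),\qquad(s,v,t),$$
such that a process running alone selects its own route. If one commits to $u$ and the other to $c$, both orders are harmless. Provided that outdated commitments are discarded, the pebble reaches $t$ and both processes read the same bit.

Second, remove the hub. Commitments to $u$ and $v$ now clash, so the processes have to agree on a way around the cycle. This is a new instance of consensus. They could try to solve it with a second object, but they would then face the same problem there.

In general, the list of walks may be very long, and so may each walk. The list is part of the protocol. The object only ever compares two vertices.

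## 3 Background

We recall types and protocols, approximate agreement, and loops.

### 3.1 Types and Protocols

A *deterministic type* consists of sets of states, operations, and responses, and a total function that maps a state and an operation to a new state and a response. It is *finite* if the three sets are finite. Our types are *oblivious*: every process may apply every operation, and the effect does not depend on the caller.

A *protocol* over $T$ consists of deterministic programs for $n$ processes and any number of registers and objects of type $T$. The protocol chooses their initial states. In a *step*, a process atomically applies an operation and updates its local state, possibly deciding a value and halting. A process is *poised* at its next operation. An *execution* is a sequence of steps from an initial configuration. We write $\beta p$ for the execution $\beta$ followed by a step of process $p$.

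A wait-free protocol solves *consensus* if all decisions are equal and each is the input of a process that has already invoked the protocol. The number $\mathrm{cons}(T)$ is the supremum of all $n$ for which such a protocol exists. Our protocols handle arbitrary inputs, and our impossibility proof needs only binary ones. By König's lemma, a wait-free protocol has finitely many executions for fixed inputs.

### 3.2 Approximate Agreement

We use wait-free approximate agreement [1], with tolerance $1$ and outputs rounded down.

**Fact A.** For all $n,h\ge1$, there is a wait-free $n$-process protocol from registers with inputs in $\{0,h\}$ and integer outputs such that any two outputs differ by at most $1$. Each output lies between the smallest and the largest input of the processes that have invoked the protocol by that time.

### 3.3 Loops

The next fact is the Novikov–Boone theorem applied to the complex of a group presentation [17, Chapters 11 and 12].

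**Fact B.** Deciding whether a closed edge path in a finite simplicial complex is contractible is $\Sigma^0_1$-complete.

The *clique complex* of a graph has the cliques as its simplices. The barycentric subdivision of a simplicial complex is the clique complex of its own graph of vertices and edges.

## 4 Walk Equivalence

For vertices of a graph $G$, we write $x\sim y$ if they are equal or adjacent. A *walk* is a nonempty sequence of vertices in which consecutive entries are related by $\sim$.

**Definition 1.** Two walks are *equivalent* if one can be transformed into the other by the following replacements of consecutive entries, used in either direction:

- $x,x$ by $x$;
- $x,y,z$ by $x,z$, where $x,y,z$ are pairwise related by $\sim$.

By the edge-path theorem [20, Section 3.6], two walks are equivalent exactly if they are homotopic, with fixed endpoints, in the clique complex of $G$.

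An *instance* $I=(G,s,t,P_0,P_1)$ consists of a finite graph, vertices $s\neq t$, and two induced paths from $s$ to $t$, called *routes*. It is *positive* if the routes are equivalent. Every walk from $s$ to $t$ within $P_\tau$ is equivalent to $P_\tau$, since we can remove repetitions and backtracking.

Attaching a new cycle along a given loop yields the first lemma below. Slowing down the walks of an equivalence yields the second. Both are proved in Appendix A.

**Lemma 2.** Deciding whether an instance is positive is $\Sigma^0_1$-hard.

**Lemma 3.** For every positive instance, there are $h,L\ge1$ and walks $\gamma^a=(\gamma^a_0,\dots,\gamma^a_L)$ from $s$ to $t$, for $0\le a\le h$, such that $\gamma^0$ stays within $P_0$, $\gamma^h$ stays within $P_1$, and
$$\gamma^a_k\sim\gamma^b_l\quad\text{whenever }|a-b|\le1\text{ and }|k-l|\le1 .$$

## 5 Translating Homotopies to Protocols

We define a type $T_{I,N}$ for every instance $I$ and every $N\ge2$. We then show that it solves consensus for $N$ processes if $I$ is positive.

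### 5.1 Construction

Let $[N]=\{1,\dots,N\}$ be a set of *names*. An object is *fresh*, *running*, *spoiled*, *closed*, or *dead*. Fresh, spoiled, and dead are single states. A running state consists of

- a winner $w\in\{0,1\}$,
- a set $E\subseteq[N]$ of enrolled names and two keys $\kappa_0,\kappa_1\in[N]\cup\{\bot\}$,
- a vertex $x$, a phase $\varphi\in\{0,1\}$, and a set $F\subseteq[N]\times\{0,1\}$ of armed pairs.

A closed state is a triple $(v,M,e)$ with $v\in\{0,1,*\}$, $M\subseteq[N]$, and $e\in\{0,1\}$. We say that the object is *closed with* $v$.

The operations are given in Table 1, where $i\in[N]$, $b,j,\tau\in\{0,1\}$, and $y$ is a vertex. In every case not listed, the state is unchanged. Every response not listed is $\bot$.

| Operation | State | Effect |
|---|---|---|
| $\mathsf{propose}(b)$ | fresh | Become running with $w=b$, $x=s$, $\varphi=0$, $E=F=\emptyset$, and $\kappa_0=\kappa_1=\bot$. |
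| $\mathsf{enroll}(i)$ | running | If $i\in E$, become spoiled. Otherwise, add $i$ to $E$. |
| $\mathsf{claim}(\tau,i)$ | running | If $i\notin E$ or $\kappa_\tau\notin\{\bot,i\}$, become spoiled. Otherwise, set $\kappa_\tau:=i$. |
| $\mathsf{arm}(i,j)$ | running | Add $(i,j)$ to $F$. |
| $\mathsf{commit}(i,j,y)$ | running, with $(i,j)\in F$ | Become spoiled if $y\not\sim x$, if $y\notin P_1$ and $\kappa_0=\bot$, or if $y\notin P_0$ and $\kappa_1=\bot$. Otherwise, set $x:=y$ and, if $j\ne\varphi$, remove all pairs $(\cdot,\varphi)$ from $F$ and then set $\varphi:=j$. |
| $\mathsf{close}$ | running or spoiled | Become $(w,\emptyset,0)$ if running with $x=t$. Otherwise, become $(*,\emptyset,0)$. |
| $\mathsf{mix}(i)$ | closed | If $i\in M$, become dead. Otherwise, add to $e$, modulo $2$, the number of names in $M$ greater than $i$, and add $i$ to $M$. |
| $\mathsf{read}$ | closed, with $M\ne\emptyset$ | If $v\ne *$, return $v$. If $v=*$, return $e$ when $M$ has even size and $0$ when it has odd size. |

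*Table 1. The type $T_{I,N}$.*

The type is finite, deterministic, oblivious, and computable from $I$ and $N$. Names are ordinary arguments, so any process may use any name.

**Commitments.** The spoiled state is the penalty: it forgets the winner. The key $\kappa_\tau$ unlocks route $P_\tau$. A key must be an enrolled name, and no name may be enrolled twice. This prevents the processes from fixing a key in advance.

**Late Commitments.** The phase is a round number modulo $2$. Leaving a round disarms all its commitments, much like an intervening store invalidates a load-linked reservation. Commitments of the current round remain effective and overwrite each other.

**Concealing the Penalty.** An object that has lost its winner still returns a bit. Mixing two distinct new names gives opposite values of $e$ in the two orders. The scheduler can use this to make the returned bit equal to the lost winner.

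### 5.2 Correctness

Let $I$ be positive, and fix $h$, $L$, and the walks of Lemma 3. We construct a consensus protocol for $n\le N$ processes by induction, where $n=1$ is trivial.

Team $0$ consists of processes $1,\dots,n-1$, and team $1$ consists of process $n$. By induction, each team $\tau$ has two separate consensus protocols $\mathrm{Agree}_\tau$ and $\mathrm{Elect}_\tau$. Let $\mathrm{Approx}$ be the protocol of Fact A. We add one fresh object $O$, registers $V_0,V_1$, and registers $D_1,\dots,D_n$ with initial value $0$. Process $i$ of team $\tau$ runs the following program.

```
 1  V_τ := Agree_τ(input)
 2  O.propose(τ);  O.enroll(i)
 3  O.claim(τ, Elect_τ(i))
 4  a := Approx(τ·h)
 5  for k = 1, …, L:
 6      O.arm(i, k mod 2)
 7      read D_1, …, D_n;  if all are < k:  O.commit(i, k mod 2, γ^a_k)
 8      D_i := k
 9  O.close;  O.mix(i);  w := O.read
10  decide the content of V_w
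```

All processes follow one of two consecutive walks. The test in line 7 ensures that a commitment from iteration $k$ takes effect only in round $k-1$ or $k$. Lemma 3 therefore rules out the penalty. In Appendix B, we prove the following.

**Theorem 4.** If $I$ is positive, then $\mathrm{cons}(T_{I,N})\ge N$.

## 6 Translating Protocols to Homotopies

We show that a consensus protocol for two processes forces the routes to be equivalent. Otherwise, every agreement reached by the protocol would depend on a further agreement that starts later in the execution.

### 6.1 Construction

Fix a wait-free consensus protocol over $T_{I,N}$ for two processes, with inputs $0$ and $1$. An execution is *finished* if some process has decided. Every execution has a finished extension.

Consider an object $O$ that changes from fresh to running. Its *trail* is the walk that starts at $s$ and gains an entry whenever a commitment sets $x$. Once $O$ stops running, its trail and its keys refer to their last values.

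We call such an object *guarded after* an execution $\pi$ if it is running at the end of $\pi$ and has been closed with $0$ or $1$ in every finished extension of $\pi$. In particular, no extension of $\pi$ spoils it or closes it with $*$.

**Definition 5.** A *contest* is an execution $\pi$ together with an *outcome* for each finished extension of $\pi$. At least two outcomes must occur, and the outcome must be of one of three kinds:

1. the decided value;
2. the equivalence class of the trail of a fixed object $O_*$ guarded after $\pi$;
3. a fixed key $\kappa_\tau$ of a fixed object $O_*$ guarded after $\pi$, where $\kappa_\tau\ne\bot$ in every finished extension.

The empty execution is a contest of the first kind, because a process running alone decides its own input.

### 6.2 Correctness

At some point, the outcome of a contest depends only on which process moves next. A race on $O_*$ cannot have this effect, since it preserves the keys and the class of the trail. A race on another running object can be concealed by the scheduler. A race between two mixes can be hidden from one of the processes. In Appendix C, we prove that only one case remains.

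**Lemma 6.** For every contest $\pi$, there are an extension $\beta$ of $\pi$ and an object $O$, fresh after $\beta$, on which the two processes $p,q$ are poised to propose different bits. No finished extension of $\beta p$ has the same outcome as a finished extension of $\beta q$.

### 6.3 Enforcing Commitment

Nothing obliges a protocol to move the pebble of an arbitrary object. For the object of Lemma 6, however, it has no choice, because the outcome depends on the winner. If the routes are inequivalent, then either the class of the trail varies or one of the keys is always needed. Both cases yield a new contest. The proof is in Appendix D.

**Lemma 7.** In the situation of Lemma 6, $O$ is guarded after $\beta pq$. If $I$ is not positive, then there is a contest with execution $\beta pq$.

If $I$ were not positive, the two lemmas would produce contests with ever longer executions. The protocol has only finitely many executions, so we obtain the following.

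**Theorem 8.** If $I$ is not positive, then $\mathrm{cons}(T_{I,N})=1$.

## 7 New Undecidable Problems

Lemma 2 and Theorems 4 and 8 give our main result.

**Theorem 9.** For every $N\ge2$, no algorithm distinguishes finite deterministic types with consensus number $1$ from those with consensus number at least $N$.

**Levels of the Hierarchy.** A wait-free protocol for binary inputs has finitely many executions. It can thus be given by finite decision trees over finitely many objects and register values. Such descriptions can be enumerated and checked, which gives membership in $\Sigma^0_1$. Hardness follows by taking $N=n$. An approximation within a factor $c$ would contradict Theorem 9 for $N>c^2$.

**Corollary 10.** For every $n\ge2$, deciding $\mathrm{cons}(T)\ge n$ for finite deterministic types is $\Sigma^0_1$-complete. No algorithm approximates $\mathrm{cons}(T)$ within a constant factor.

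**Step Complexity.** Given a bound on the number of steps, the enumeration above becomes a finite search, up to renaming objects and register values.

**Corollary 11.** No computable function of $T$ bounds the number of steps needed for two-process consensus, over all finite deterministic types $T$ that solve it.

**Other Conventions.** Theorem 4 uses only fresh objects, whereas Theorem 8 allows arbitrary initial states. The results therefore also hold if types have a prescribed initial state. They hold as well if a protocol may use only one object besides registers. The number of objects in Section 5.2 depends only on $N$, so we can combine them into one object whose operations each address one component. Theorem 8 still applies to the combined type, because separate objects of type $T_{I,N}$ simulate it.

## 8 Conclusion

The consensus number of a type cannot be computed from its transition table, even if the type is finite and deterministic. By penalizing incompatible commitments, a finite object makes every correct protocol witness a homotopy, whose size admits no computable bound. The decision procedures for readable, read-modify-write, and one-shot types therefore do not extend to all finite types.

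Our types use a finite set of names, so the construction does not settle whether $\mathrm{cons}(T)=\infty$ is decidable. This remains a direction for future work.

## References

1. H. Attiya, N. Lynch, N. Shavit. Are wait-free algorithms fast? *J. ACM* 41(4), 1994.
2. R. Beutner, B. Finkbeiner, J. Hecking-Harbusch. Translating asynchronous games for distributed synthesis. *CONCUR*, 2019. arXiv:1907.00829.
3. O. Biran, S. Moran, S. Zaks. A combinatorial characterization of the distributed 1-solvable tasks. *J. Algorithms* 11(3), 1990.
4. C. Delporte-Gallet, P. Fatourou, H. Fauconnier, E. Ruppert. When is recoverable consensus harder than consensus? *PODC*, 2022.
5. F. Fich, E. Ruppert. Hundreds of impossibility results for distributed computing. *Distributed Computing* 16, 2003.
6. M. Fischer, N. Lynch, M. Paterson. Impossibility of distributed consensus with one faulty process. *J. ACM* 32(2), 1985.
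7. E. Gafni, E. Koutsoupias. Three-processor tasks are undecidable. *SIAM J. Comput.* 28(3), 1999.
8. M. Herlihy. Wait-free synchronization. *ACM TOPLAS* 13(1), 1991.
9. M. Herlihy, S. Rajsbaum. The decidability of distributed decision tasks. *STOC*, 1997.
10. M. Herlihy, E. Ruppert. On the existence of booster types. *FOCS*, 2000.
11. P. Jayanti. Robust wait-free hierarchies. *J. ACM* 44(4), 1997.
12. P. Jayanti, S. Toueg. Some results on the impossibility, universality, and decidability of consensus. *WDAG*, 1992.
13. W.-K. Lo, V. Hadzilacos. All of us are smarter than any of us: nondeterministic wait-free hierarchies are not robust. *SIAM J. Comput.* 30(3), 2000.
14. A. Muscholl, I. Walukiewicz. Distributed synthesis for acyclic architectures. *FSTTCS*, 2014.
15. S. Ovens. Determining recoverable consensus numbers. arXiv:2405.04775, 2024.
16. V. Pratt. Modeling concurrency with geometry. *POPL*, 1991.
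17. J. Rotman. *An Introduction to the Theory of Groups*, 4th edition. Springer, 1995.
18. E. Ruppert. Determining consensus numbers. *SIAM J. Comput.* 30(4), 2000.
19. E. Schenk. The consensus hierarchy is not robust. *PODC*, 1997.
20. E. Spanier. *Algebraic Topology*. McGraw-Hill, 1966.

## A Walk Equivalence

**Proof of Lemma 2.** We reduce from Fact B. After barycentric subdivision, the complex is the clique complex of a graph $G_0$. Write the loop as $y_0,\dots,y_{c-1}$, with indices modulo $c$. By repeating entries, we may assume $c\ge4$.

Obtain $G$ by adding a cycle of new vertices $z_0,\dots,z_{c-1}$ and joining each $z_k$ to $y_k$ and $y_{k+1}$. The sets $\{z_k,y_k,y_{k+1}\}$ and $\{z_k,z_{k+1},y_{k+1}\}$ are cliques. Hence, the new cycle is freely homotopic to the loop in the clique complex of $G$.

The map that fixes $G_0$ and sends $z_k$ to $y_k$ preserves $\sim$. It is therefore a simplicial retraction of the clique complexes. So the loop is contractible over $G$ exactly if it is contractible over $G_0$.

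Let $s=z_0$, $t=z_2$, $P_0=(z_0,z_1,z_2)$, and $P_1=(z_0,z_{c-1},\dots,z_2)$. Both paths are induced. They are equivalent exactly if the new cycle is contractible. ∎

**Proof of Lemma 3.** Take a sequence of walks from $P_0$ to $P_1$ in which consecutive walks differ by one replacement. Choose $L$ such that each has at most $L+1$ entries. A *padding* of a walk is obtained by repeating entries until there are exactly $L+1$.

Call two walks with $L+1$ entries *neighbors* if they differ in at most one position and their entries there are related by $\sim$. Neighbors satisfy the condition required of consecutive walks. It thus suffices to connect a padding of $P_0$ to a padding of $P_1$ by a chain of neighbors.

Any two paddings of the same walk are connected, because changing $x,x,y$ into $x,y,y$ shifts a repetition from one entry to the next. Now let $W'$ arise from $W$ by deleting an entry.

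- If the replacement is $x,x$ by $x$, every padding of $W$ is a padding of $W'$.
- If it is $x,y,z$ by $x,z$, pad $W$ by repeating its last entry. Changing this occurrence of $y$ into $x$ gives a neighbor that is a padding of $W'$.

Concatenating these chains proves the lemma. We repeat a walk if necessary to obtain $h\ge1$. ∎

## B Translating Homotopies to Protocols

**Proof of Theorem 4.** The program is wait-free. We first consider an execution up to the first $\mathsf{close}$ on $O$ and show that $O$ is not spoiled.

*Names and keys.* Each process proposes before its other operations on $O$, so these find $O$ no longer fresh. Each name is enrolled once. All members of a team claim the same name. That name belongs to a process that has invoked $\mathrm{Elect}_\tau$ and has therefore enrolled. Hence, neither $\mathsf{enroll}$ nor $\mathsf{claim}$ spoils $O$.

Suppose a process obtains $a$ in line 4. If $a<h$, some member of team $0$ has invoked $\mathrm{Approx}$, so $\kappa_0$ is set. If $a>0$, then likewise $\kappa_1$ is set. The walk $\gamma^0$ does not need $\kappa_1$, and $\gamma^h$ does not need $\kappa_0$. Thus, no commitment lacks a key.

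*Rounds.* Let $K$ be the number of phase changes so far, so that $\varphi=K\bmod2$. Let $D=\max_jD_j$. We maintain two invariants:

1. $D\le K\le D+1$ and $K\le L$.
2. If $K=0$, then $x=s$. Otherwise, $x=\gamma^b_K$ for some output $b$ of $\mathrm{Approx}$.

Both hold initially. Consider a commitment of process $i$ in iteration $k$. Since $D_i=k-1$, we have $K\ge k-1$ from the preceding $\mathsf{arm}$ onward. All registers were below $k$ when $i$ read them. As they never decrease, they were also below $k$ at the $\mathsf{arm}$. So $K\le k$ held at the $\mathsf{arm}$. We distinguish two cases at the time of the commitment.

- Suppose $K>k$. The change from round $k$ to round $k+1$ occurred after the $\mathsf{arm}$ and removed $(i,k\bmod2)$ from $F$. Only process $i$ arms this pair. The commitment has no effect.
- Suppose $K\in\{k-1,k\}$. The only possible phase change since the $\mathsf{arm}$ is from $k-1$ to $k$, which removes only pairs of the other phase. So the pair is still armed. By invariant 2, Fact A, and Lemma 3, we have $\gamma^a_k\sim x$. The commitment succeeds and leaves $K=k$ and $x=\gamma^a_k$. Since $D_i=k-1$, both invariants are preserved.

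In either case, $K\ge k$ afterwards. If the process skips the commitment, it has read a value of at least $k$, and again $K\ge k$. Line 8 therefore preserves invariant 1.

*Decisions.* At the first $\mathsf{close}$, the caller has $D_i=L$. Hence, $K=L$ and $x=t$, and $O$ is closed with its winner $w$. From then on, only mixes change its state. They use distinct names, so $O$ never dies. Every process mixes before it reads and therefore reads $w$.

The first proposer wrote $V_w$ before proposing. All writes to $V_w$ store the result of $\mathrm{Agree}_w$. So all processes decide this value, which is the input of a process that has invoked the protocol. ∎

## C Critical Executions

**Proof of Lemma 6.** Let $\beta$ be a longest extension of $\pi$ from which at least two outcomes are reachable. It is not finished, because the outcome of a finished execution no longer changes. By maximality, each of $\beta p$ and $\beta q$ admits exactly one outcome, and these two outcomes differ.

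We say that an extension of $\beta p$ and an extension of $\beta q$ *match* if

- some process has the same local state after both,
- this process has decided, or all objects and registers have the same states after both, and
- $O_*$, if the contest has one, has equivalent trails and equal keys in both.

Matching executions cannot exist: running that process alone until it decides would give the same outcome in both. The third condition holds whenever both executions apply the same sequence of operations to $O_*$. We now exclude every case except the claimed one.

**Case 1: Commuting and overwritten steps.** If the pending operations address different objects, then $\beta pq$ and $\beta qp$ match. If both write the same register, then $\beta pq$ and $\beta q$ match. The latter two also match if the operation of $p$ leaves the state of its object unchanged, since it adds at most a repeated entry to a trail. The same holds with $p$ and $q$ exchanged.

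From now on, both operations address one object $O$ of type $T_{I,N}$, and each changes its state when applied after $\beta$. In particular, $O$ is not dead, and both operations return $\bot$ in either order.

**Case 2: $O=O_*$.** The outcome is not yet determined, so $O$ is running. Since $O$ is guarded, neither order of the operations spoils it or closes it with $*$.

Suppose one process, say $p$, is poised to close $O$. Then $x=t$ after $\beta$, and $O$ is also closed at $t$ in $\beta qp$. The step of $q$ therefore adds at most a repetition of $t$ to the trail. It does not change a key that is already set, and the key of a contest of the third kind is set because $p$ is about to close $O$. So $\beta p$ and $\beta qp$ lead to the same outcome, a contradiction.

Otherwise, the operations are among $\mathsf{enroll}$, $\mathsf{claim}$, $\mathsf{arm}$, and armed commitments.

- As no penalty occurs, $\mathsf{enroll}$ and $\mathsf{claim}$ commute with each of these operations. Two $\mathsf{arm}$ operations commute as well.
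- An $\mathsf{arm}$ of $p$ commutes with a commitment of $q$, unless the commitment removes the newly armed pair. In that case, $\beta pq$ and $\beta q$ match.
- Let $p$ be poised at $\mathsf{commit}(i,j,y)$ and $q$ at $\mathsf{commit}(i',j',z)$. By symmetry, assume $j=\varphi$ or $j=j'$. The step of $p$ then leaves $(i',j')$ armed, and $O$ has the same state after $\beta pq$ as after $\beta q$. The trails end in $x,y,z$ and in $x,z$, respectively. As no penalty occurs, we have $x\sim y$, $y\sim z$, and $x\sim z$. The trails are equivalent, so the executions match.

**Case 3: $O$ is running or spoiled, and is not $O_*$.** Let $w$ be its winner after $\beta$, or $0$ if it is spoiled. Neither pending operation is a mix, since a mix would not change the state. The configurations after $\beta pq$ and $\beta qp$ differ at most in $O$. Either $O$ is closed in both, with $M=\emptyset$, or it is closed in neither. It can only be closed with $w$ or $*$.

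We extend both executions by the same schedule and stop as soon as a process decides.

1. Run $p$ alone until $O$ is closed and $p$ is poised to mix on $O$.
2. Do the same for $q$.
3. If the two mixes use distinct names outside $M$, apply them in the order that gives $e=w$. Otherwise, apply them in any order, which makes $O$ dead.
4. Repeat.

By induction on the steps, the processes receive the same responses in both executions. Indeed, $O$ closes at the same step in both, and afterwards $M$ and $e$ agree. At every read of the closed object, either $M$ is empty, or $M$ has even size and $e=w$. The response is $\bot$ in the first case and $w$ in the second, regardless of whether $v=w$ or $v=*$. All other responses of $O$ are $\bot$.

By wait-freedom, a process eventually decides. The resulting executions match.

**Case 4: $O$ is closed.** Both operations are mixes, and $O$ is not $O_*$. Unless their names are distinct and outside $M$, both orders make $O$ dead, and $\beta pq$ matches $\beta qp$. So assume that they are distinct and outside $M$. The two orders then give opposite values of $e$. Below, $M$ refers to the state after $\beta$.

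Suppose $M$ has odd size. After $\beta pq$ and $\beta qp$, the number of mixed names is again odd, so reads do not reveal $e$. In both executions, run $p$ alone until it decides or is poised to mix on $O$, and then do the same for $q$. If a process decides, the executions match. Otherwise, apply the two new mixes in opposite orders in the two executions. Either $O$ is dead in both, or its states are now equal. Again, the executions match.

Suppose $M$ has even size. By symmetry, assume that $e=0$ after $\beta pq$. A read then has the same response after $\beta pq$ as after $\beta q$: it returns $v$ if $v\ne*$ and $0$ otherwise. Run $q$ alone after both executions until it decides or is poised to mix on $O$. If it decides, the executions match.

Otherwise, apply its new mix in the first execution. In the second, both this mix and the original mix of $p$ are pending, and we apply both. If the new name is a repetition, $O$ is dead in both executions. If not, we choose the order that gives the same $e$ as in the first execution. The resulting executions match.

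**Case 5: $O$ is fresh.** Both operations are proposals. If they propose the same bit, then $\beta pq$ and $\beta qp$ match. Hence, they propose different bits. ∎

## D Enforcing Commitment

**Proof of Lemma 7.** Let $\pi'=\beta pq$. The configurations after $\beta pq$ and $\beta qp$ differ only in the winner of $O$. Moreover, $O$ is not $O_*$, because $O$ is fresh after $\beta$.

*The object is guarded.* Suppose that $\pi'\alpha$ is finished and that $O$ has not been closed with $0$ or $1$ in it. The winner influences a response only through such a closing. The steps $\alpha$ can therefore also be taken after $\beta qp$, with the same responses. The two finished executions have the same outcome in the given contest, which contradicts Lemma 6. So $O$ is guarded after $\pi'$.

*The new contest.* Assume that $I$ is not positive. If the trail of $O$ falls into two different classes in finished extensions of $\pi'$, we have a contest of the second kind.

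Otherwise, all these trails lie in one class. As the routes are inequivalent, there is a $\tau$ such that this class does not contain $P_{1-\tau}$. In a finished extension with $\kappa_\tau=\bot$, the trail would lead from $s$ to $t$ within $P_{1-\tau}$ and would thus be equivalent to $P_{1-\tau}$. Hence, $\kappa_\tau$ is set in every finished extension of $\pi'$.

Suppose that it always has the same value $i$. Then every finished extension applies $\mathsf{enroll}(i)$ to $O$ while $O$ is running, since no name is enrolled after $\pi'$. Run $p$ alone after $\pi'$ and stop it just before this operation. At that point, $O$ is running and $i$ is not enrolled. Running $q$ alone therefore also leads to $q$ being poised at $\mathsf{enroll}(i)$ on the running object. Applying both operations spoils $O$, although it is guarded.

So $\kappa_\tau$ takes at least two values, and we have a contest of the third kind. ∎
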